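# Equations on a Finite Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\subset\mathbb P^n$ be a closed subscheme of codimension $c$ which is locally defined by $\ell$ equations. We construct a finite cover of $\mathbb P^n$, of degree at most $\deg Y$, on which the inverse image of $Y$ is the set-theoretic intersection of $\ell+c+1$ hypersurfaces. If $Y$ contains a complete intersection of codimension $t$, then $\ell+t+1$ hypersurfaces suffice on $\mathbb P^n$ itself. For smooth $Y$ the first bound is $2c+1$, which is within two of the best possible. In every even linkage class of locally Cohen-Macaulay subschemes of codimension two, the general degeneracy loci need at most $\sqrt n+4$ hypersurfaces on a finite cover. In characteristic zero this is sharp up to an additive constant.

## Introduction

Linkage measures how far a subscheme of $\mathbb P^n$ is from being a complete intersection. In codimension two the answer is given by Rao's correspondence [15], which Nollet [13] extended to all subschemes of pure codimension two. An older measure is the number of hypersurfaces needed to cut out the subscheme as a set. Kronecker showed that $n+1$ suffice, and Eisenbud and Evans [4] lowered this to $n$. Better bounds are known for particular families, such as determinantal varieties [3] and scrolls [1]; see [10] for the affine problem.

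Cohomology suggests that the true number depends on the codimension and the local structure, and not on $n$. The complement of an intersection of $r$ hypersurfaces is a union of $r$ affine open sets. By the work of Barth [2], Hartshorne [7], Ogus [14] and Faltings [5], the complement of a smooth subvariety of codimension $c$ has cohomological dimension at most $2c-2$, as though it were a union of $2c-1$ affine open sets. The purpose of this paper is to produce hypersurfaces which account for such vanishing, at the cost of a finite cover and two more equations.

In the first section we give two ways of gluing equations. One shows that a locally principal closed subset of an affine scheme is defined by three functions, however many open sets are needed to make it principal. The other passes from a hypersurface and its complement to a projective scheme by means of a link.

In the second section we prove the main theorems. A subscheme which is locally defined by $\ell$ equations and contains an intersection of $t$ hypersurfaces is cut out by $\ell+t+1$ hypersurfaces (theorem 2.5). Every subscheme of $\mathbb P^n$ of codimension $c$ acquires such an intersection, with $t=c$, on an explicit finite cover. This gives the bound $\ell+c+1$ (theorem 2.7). Neither bound involves $n$ or the degree, and both hold in every characteristic. The equations are homogeneous, so they cover the projective complement by affine open sets.

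The third section applies this to smooth subvarieties, to unions of complete intersections and to even linkage classes. In each case we compare the result with a lower bound (see remarks 3.2 and 3.4 and theorem 3.7).

These results fall short of what one would like. I have not been able to remove the finite cover from theorem 2.7, and the bounds say nothing about whether a curve in $\mathbb P^3$ is the intersection of two surfaces.

Throughout, $k$ is an algebraically closed field.

## Two Gluing Constructions

In this section we show how to combine equations which are given on different pieces of a scheme. We begin with some notation.

**Definition 1.1.** Let $X$ be a projective scheme over $k$ with an ample line bundle $\mathcal L$. A *form* on $X$ is a section of a positive power of $\mathcal L$. A closed subset $Y$ is *cut out by $r$ forms* if it is the common zero set of $r$ forms. For affine $X$ we speak in the same way of a subset *cut out by $r$ functions*. We write $X_\sigma$ for the open set where a form or function $\sigma$ does not vanish.

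**Definition 1.2.** For a ring $B$, let $E_3(B)$ be the group generated by the elementary $3\times3$ matrices $e_{ij}(q)$. For columns $P,P'\in B^3$ we write $P\sim P'$ if $P'\in E_3(B)P$. We put $e_1=(1,0,0)$.

The next lemma belongs to the standard calculus of unimodular rows, due to Vaserstein and Suslin (see [9]). We include a proof.

**Lemma 1.3.** *Let $(a,b,c)\in B^3$ be unimodular, and let $u\in B$ be a unit modulo $a$. Then $(a,b,c)\sim(a,u^2b,c)$. The same holds with the coordinates permuted.*

*Proof.* Over $B/aB$ the column $v=(b,c)$ is unimodular, so it is the first column of some $\alpha\in SL_2(B/aB)$. Let $D=\operatorname{diag}(u,u^{-1})$. The matrix $D\alpha D\alpha^{-1}$ takes $v$ to $(u^2b,c)$.

By Whitehead's lemma $D$ is a product of elementary matrices. Hence $D\alpha D\alpha^{-1}$ is a product of matrices $1+\lambda xx^\perp$, where $x$ is a column of length two and $x^\perp$ is the row $(-x_2,x_1)$. Lift each $\lambda$ and $x$ to $B$. Since $x^\perp x=0$, we have
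$$
\begin{pmatrix}1&0\\0&1+\lambda xx^\perp\end{pmatrix}
=\left[\begin{pmatrix}1&0\\ \lambda x&1\end{pmatrix},
\begin{pmatrix}1&x^\perp\\0&1\end{pmatrix}\right]\in E_3(B).
$$
Thus $(a,b,c)\sim(a,b',c')$ with $b'\equiv u^2b$ and $c'\equiv c$ modulo $a$. Two more elementary operations finish the proof. The last assertion holds because permutation matrices normalize $E_3(B)$. $\square$

For $d,q\in B$, let $S(d,q)$ be the linear map
$$
S(d,q)(P_1,P_2,P_3)=(dP_2+qP_1,\ dP_3,\ dP_1).
$$

**Lemma 1.4.** *The maps $S(d,q)$ have the following properties.*

1. *Every element of $E_3(B)$ is a nonempty product of maps $S(1,q)$.*
2. *Let $P\in B^3$ be unimodular, and suppose that $P_1$ and $q$ are units modulo an element $\delta$. Then $P'=S(\delta^2,q)P$ satisfies $P'\sim P$, and $P'_1$ is a unit modulo $\delta$.*

*Proof.* The map $C=S(1,0)$ is a cyclic permutation, so $C^3=1$ and $C\in E_3(B)$. Also $S(1,q)=Ce_{21}(q)$. The products of the $S(1,q)$ therefore form a group containing $e_{21}(q)$ and its conjugates $e_{32}(q)$ and $e_{13}(q)$. The other elementary matrices are commutators of these. This proves (1).

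For (2), note that $P'_1\equiv qP_1$ modulo $\delta$. Thus $\delta$ is a unit both modulo $P_1$ and modulo $P'_1$. Lemma 1.3 gives
$$
P\sim(P_1,\delta^2P_2,\delta^2P_3)\sim(P_1,P'_1,\delta^2P_3)\sim(\delta^2P_1,P'_1,\delta^2P_3),
$$
and $C$ takes the last column to $P'$. $\square$

**Proposition 1.5.** *Let $X=\operatorname{Spec}A$ be noetherian, and let $Y\subset X$ be a closed subset which is locally the zero set of one function. Then $Y$ is cut out by three functions.*

*Proof.* The inclusion of $U=X-Y$ in $X$ is an affine morphism, so $U=\operatorname{Spec}B$ with $B$ noetherian. Let $I\subset A$ be the radical ideal of $Y$, and let $J$ be the image of $I$ in $B$. For $g\in I$ we have $B_g=A_g$. Hence for each $\beta\in B$,
$$
g^N\beta\in J\quad\text{for } N\gg0. \tag{1}
$$
We prove the following statement.

$(*)$ There is a column $F$ with entries in $J$ such that $F\sim e_1$ over $B$.

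This suffices, because lifts to $I$ of the entries of $F$ vanish on $Y$ and have no common zero on $U$.

Choose $a_1,\dots,a_m\in A$ with $\sum a_i=1$ such that $Y$ is the zero set of one function on each $X_{a_i}$. We use induction on $m$. If $m=1$ and $Y=V(g)$, then $g$ is a unit of $B$ and we take $F=(g,0,0)$.

Suppose that $m>1$, and put $b=a_m$ and $a=1-b$. The elements $a_i/a$ with $i<m$ give such a covering of $X_a$. By induction there is a column $f$ with entries in $J_a$ such that $f\sim e_1$ over $B_a$. By lemma 1.4 we can write
$$
f=S(1,q_r)\cdots S(1,q_1)e_1,\qquad q_i\in B_a,\quad r\ge1 .
$$
Choose a power $\sigma$ of $a$ so large that

- each $\sigma q_i$ is the image of an element $p_i\in B$;
- $\sigma f$ is the image of a column $f'$ with entries in $J$;
- $\sigma$ annihilates the kernel of $B\to B_a$.

By the last condition, $\sigma B\to B_a$ is injective.

Let $z$ be an indeterminate, and define
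$$
S_i(z)=S\bigl((\sigma+z)^2,\ (\sigma+z)p_i+z\bigr),\qquad
\Phi(z)=S_r(z)\cdots S_1(z)e_1\in B[z]^3 .
$$
Over $B_a$ we have $S_i(0)=\sigma^2S(1,q_i)$. Thus $\Phi(0)$ and $\sigma^{2r-1}f'$ have the same image $\sigma^{2r}f$ in $B_a^3$. Both lie in $\sigma B^3$, so they are equal. In particular, $\Phi(0)$ has entries in $J$.

Choose $g\in A$ whose zero set on $X_b$ is $Y\cap X_b$. After replacing $g$ by $bg$, we may assume that $g\in I$. Apply (1) to the coefficients of the positive powers of $z$ in $\Phi(z)$. We find that for $\rho=g^N$ with $N\gg0$, the column $F=\Phi(\rho)$ has entries in $J$.

It remains to show that $F\sim e_1$. A point of $U$ at which $a$ vanishes lies in $X_b$, so $g$ does not vanish there. Hence $(\sigma,\rho)=B$, and $\rho$ is a unit modulo $\delta=\sigma+\rho$. Now $S_i(\rho)=S(\delta^2,\delta p_i+\rho)$, and $\delta p_i+\rho$ is a unit modulo $\delta$. Applying lemma 1.4(2) $r$ times, starting from $e_1$, gives $F\sim e_1$. $\square$

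**Remark 1.6.** In terms of commutative algebra, an ideal of a noetherian ring which is locally principal up to radical has the same radical as an ideal with three generators.

Our second construction concerns projective schemes. Its last step is the idempotent argument used by Mohan Kumar [11].

**Proposition 1.7.** *Let $X$ be a projective scheme, $Y\subset X$ a closed subset and $\sigma$ a form with zero scheme $H$. Suppose that $Y\cap H$ is cut out by $s$ forms on $H$, and that $Y\cap X_\sigma$ is cut out by $s$ functions on $X_\sigma$. Then $Y$ is cut out by $s+1$ forms on $X$.*

*Proof.* After replacing $\mathcal L$ by a power, we may assume that $\sigma$ is a section of $\mathcal L$. Give $Y$ its reduced structure.

Take forms on $H$ which cut out $Y\cap H$. Their high powers vanish on the scheme $Y\cap H$, so they extend by zero to the scheme $Y\cup H$. By Serre's vanishing theorem, still higher powers extend to $X$. We obtain forms $\rho_1,\dots,\rho_s$ on $X$, of a common degree $m$, which vanish on $Y$ and cut out $Y\cap H$ on $H$.

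Let $f_1,\dots,f_s$ cut out $Y$ on the affine scheme $X_\sigma$, and let $\mathfrak b$ be the ideal which they generate. After replacing the $\rho_i$ by powers, we may assume that $\rho_i/\sigma^m\in\mathfrak b^2$ and that $\sigma^{m-1}f_i$ extends to a form $\varphi_i$ on $X$. Put
$$
h_i=\rho_i+\sigma\varphi_i .
$$
The $h_i$ cut out $Y\cap H$ on $H$.

On $X_\sigma$, the ideal $\mathfrak a$ generated by the $h_i/\sigma^m$ satisfies $\mathfrak b=\mathfrak a+\mathfrak b^2$. By Nakayama's lemma there is an $e\in\mathfrak b$ with $(1-e)\mathfrak b\subset\mathfrak a$, and then $\mathfrak b=\mathfrak a+(e)$. For large $j$, the section $\sigma^je$ extends to a form $h_0$ vanishing on $H$. The forms $h_0,h_1,\dots,h_s$ cut out $Y$ both on $H$ and on $X_\sigma$. $\square$

**Remark 1.8.** The forms $h_1,\dots,h_s$ play the part of a link. They cut out the union of $Y$ and a residual set, and the residual set meets $Y$ only along $H$. This is why one more form removes it.

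## The Local-Global Theorem

In this section we prove the main theorems. The local hypothesis is most conveniently stated in terms of the analytic spread of Northcott and Rees [12].

**Definition 2.1.** Let $X$ be a scheme of finite type over $k$, and let $\ell\ge1$. A closed subscheme $Y\subset X$ has *spread at most $\ell$* if every fibre of the blowing up of $X$ along $Y$ has dimension at most $\ell-1$.

**Remark 2.2.** If the ideal of $Y$ is locally generated by $\ell$ elements, then $Y$ has spread at most $\ell$. The condition is preserved by inverse image under any morphism $X'\to X$, since the blowing up of $X'$ is a closed subscheme of the pullback of the blowing up of $X$.

**Lemma 2.3.** *Let $T$ be of finite type over $k$, and let $E\subset T\times\mathbb P^{m-1}$ be a closed subset whose fibres over $T$ have dimension at most $e$, where $e\ge1$. If $G$ is a general homogeneous polynomial of degree $D>\dim T$, then the fibres of $E\cap V(G)$ have dimension at most $e-1$.*

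*Proof.* Let $W$ be the space of homogeneous polynomials of degree $D$. The set $Z$ of pairs $(y,G)$ with $\dim(E_y\cap V(G))\ge e$ is closed in $T\times W$. For a closed point $y$, the fibre $Z_y$ consists of the $G$ which vanish on one of the finitely many $e$-dimensional components of $E_y$. A variety of positive dimension imposes at least $D+1$ conditions on $W$. Hence $\dim Z\le\dim T+\dim W-D-1<\dim W$, and $Z$ does not dominate $W$. $\square$

**Proposition 2.4.** *Let $X=\operatorname{Spec}A$ be of finite type over $k$, and let $Y\subset X$ be a closed subscheme of spread at most $\ell$. Then $Y$ is cut out by $\ell+2$ functions.*

*Proof.* Let $I=(a_1,\dots,a_m)$ be the ideal of $Y$. These generators embed the exceptional divisor $E$ of the blowing up in $Y\times\mathbb P^{m-1}$. Its fibre over a closed point $y$ with maximal ideal $\mathfrak m$ is
$$
E_y=\operatorname{Proj}\bigoplus_j I^j/\mathfrak mI^j .
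$$
Applying lemma 2.3 repeatedly, we find homogeneous polynomials $G_1,\dots,G_{\ell-1}$ of positive degree such that each $E_y\cap V(G_1,\dots,G_{\ell-1})$ is finite. Put $h_i=G_i(a_1,\dots,a_m)\in I$.

Given $y$, choose a linear polynomial $L$ which vanishes at no point of this finite set, and put $g=L(a_1,\dots,a_m)$. The $G_i$ and $L$ have no common zero on $E_y$, so for large $j$,
$$
I^j=\sum_i h_iI^{j-\deg G_i}+gI^{j-1}+\mathfrak mI^j .
$$
By Nakayama's lemma, $I^j\subset(h_1,\dots,h_{\ell-1},g)$ near $y$.

It follows that $Y$ is locally the zero set of one function on the affine scheme $V(h_1,\dots,h_{\ell-1})$. By proposition 1.5 it is cut out there by three functions. Lifting them to $A$ and adjoining the $h_i$ gives $\ell+2$ functions. $\square$

**Theorem 2.5.** *Let $X$ be a projective scheme over $k$ and $Y\subset X$ a closed subset. Suppose that $Y$ contains the common zero set $M$ of $t\ge1$ forms, and that $Y-M$ is the support of a closed subscheme of $X-M$ of spread at most $\ell$. Then $Y$ is cut out by $\ell+t+1$ forms.*

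*Proof.* Let $M=V(w_1,\dots,w_t)$ and put $X_j=V(w_{j+1},\dots,w_t)$, so that $X_0=M$ and $X_t=X$. For $j\ge1$, the scheme $X_j-X_{j-1}=(X_j)_{w_j}$ is affine and maps to $X-M$. By remark 2.2 and proposition 2.4, $Y$ is cut out on it by $\ell+2$ functions.

We show by induction that $Y\cap X_j$ is cut out by $\ell+j+1$ forms on $X_j$ for $1\le j\le t$. For $j=1$, multiply the $\ell+2$ functions by a high power of $w_1$. They extend to forms on $X_1$ which vanish on $X_0$. Since $X_0\subset Y$, these forms cut out $Y\cap X_1$.

For $j\ge2$, apply proposition 1.7 to $X_j$ with $\sigma=w_j$ and $s=\ell+j\ge\ell+2$. $\square$

To use theorem 2.5 we need an intersection of few hypersurfaces inside $Y$. We obtain one from the cone which appears in the classical proof of the moving lemma.

**Proposition 2.6.** *Let $Z\subset\mathbb P^n$ be an integral subvariety of codimension $c\ge1$. There are a projective variety $X$, a finite surjective morphism $\pi:X\to\mathbb P^n$ of degree $\deg Z$, and sections $w_1,\dots,w_c$ of $\pi^*\mathcal O(1)$ whose zero scheme is mapped isomorphically onto $Z$.*

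*Proof.* Put $d=n-c$, and choose coordinates such that $x_0,\dots,x_d$ have no common zero on $Z$. Let $X\subset\mathbb P^{n+c}$ be the cone defined by the equations of $Z$, where the coordinates are $x_0,\dots,x_n,w_1,\dots,w_c$. It is a variety of dimension $n$ and degree $\deg Z$. Define
$$
\pi(x,w)=(x_0:\dots:x_d:x_{d+1}+w_1:\dots:x_n+w_c).
$$
Suppose that these linear forms vanish at a point of the affine cone over $X$. Then $x_0=\dots=x_d=0$, so $x=0$, and hence $w=0$. Thus $\pi$ is a linear projection whose centre misses $X$. It is therefore finite and surjective of degree $\deg X$. On $V(w_1,\dots,w_c)=Z$ it is the inclusion. $\square$

**Theorem 2.7.** *Let $Y\subset\mathbb P^n$ be a nonempty closed subscheme of dimension $n-c$, with $c\ge1$, and of spread at most $\ell$. Then there is a finite surjective morphism $\pi:X\to\mathbb P^n$ from a variety, of degree at most $\deg Y$, such that $\pi^{-1}(Y)$ is the common zero set of $\ell+c+1$ sections of a power of $\pi^*\mathcal O(1)$. In particular, $\pi^{-1}(\mathbb P^n-Y)$ is a union of $\ell+c+1$ affine open sets.*

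*Proof.* Apply proposition 2.6 to an irreducible component $Z$ of $Y$ of dimension $n-c$. Then $\pi^{-1}(Y)$ contains $V(w_1,\dots,w_c)$, and it has spread at most $\ell$ by remark 2.2. Apply theorem 2.5 with $\mathcal L=\pi^*\mathcal O(1)$ and $t=c$, and raise the forms to a common degree. $\square$

**Remark 2.8.** Here is the algebraic statement. Let $I\subset R=k[x_0,\dots,x_n]$ be a homogeneous ideal of height $c$, where $1\le c\le n$. Suppose that $I$ is generated by $\ell$ elements at each relevant homogeneous prime. Then there is a module-finite graded extension domain $R'$ of $R$ in which $IR'$ is generated up to radical by $\ell+c+1$ homogeneous elements.

## Smooth Varieties and Even Linkage Classes

We now apply the theorems of the previous section and compare them with lower bounds. To shorten the statements, we say that $Y\subset\mathbb P^n$ is *cut out by $r$ forms on a finite cover* if there is a finite surjective morphism $\pi:X\to\mathbb P^n$ such that $\pi^{-1}(Y)$ is cut out by $r$ forms for $\pi^*\mathcal O(1)$. Passing to a dominating component, we may always take $X$ to be integral.

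**Corollary 3.1.** *A local complete intersection of codimension $c$ in $\mathbb P^n$, and in particular a smooth subvariety, is cut out by $2c+1$ forms on a finite cover.*

*Proof.* Take $\ell=c$ in theorem 2.7. $\square$

**Remark 3.2.** The number $2c+1$ cannot be lowered below $2c-1$. Over $\mathbb C$, let $Y$ be the Segre variety $\mathbb P^1\times\mathbb P^c\subset\mathbb P^{2c+1}$. Its complement $U$ consists of the $2\times(c+1)$ matrices of rank two up to scalars. This is a $PGL_2$-bundle over the Grassmannian of planes in $\mathbb C^{c+1}$. The top class in the Leray spectral sequence gives $H^{4c-1}(U,\mathbb Q)\ne0$.

Since $U$ is smooth, its rational cohomology injects into that of any finite cover. A union of $r$ affine open sets of dimension $2c+1$ has no cohomology in degrees above $2c+r$. Hence $r\ge2c-1$.

When $Y$ already contains a complete intersection, no cover is needed.

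**Corollary 3.3.** *Let $Y\subset\mathbb P^n$ be a nonempty finite union of complete intersections of codimension $c$, at most $j$ of which pass through any point. Then $Y$ is the intersection of $j(c-1)+c+2$ hypersurfaces. In particular, any number of general linear subspaces of codimension $c$ can be cut out by $\lfloor n/c\rfloor(c-1)+c+2$ hypersurfaces.*

*Proof.* Give $Y$ the scheme structure defined by the product of the ideals. The blowing up of this product is a closed subscheme of the fibre product of the individual blowings up. Hence $Y$ has spread at most $j(c-1)+1$. Apply theorem 2.5 with $t=c$. $\square$

**Remark 3.4.** Suppose that exactly $j$ of the subspaces meet at a point, transversally. Near that point the complement is that of the model $(\mathbb A^c-0)^j\times\mathbb A^{n-jc}$. By the Künneth formula at least $j(c-1)+1$ equations are needed. Thus the bound is within $c+1$ of the true number.

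We turn to subschemes of pure codimension two. By [13, corollary 2.12], an even linkage class corresponds to a stable equivalence class of reflexive sheaves $\mathcal N$. Its members are the subschemes $Y$ which have a resolution
$$
0\to\mathcal P\to\mathcal N\to\mathcal I_Y(h)\to0
$$
with $\mathcal N$ in that class and $\mathcal P$ a direct sum of line bundles. The members are locally Cohen-Macaulay exactly when $\mathcal N$ is locally free.

**Corollary 3.5.** *Let an even linkage class correspond to a sheaf $\mathcal N_0\ne0$ with no line bundle summands, and suppose that $\mathcal N_0$ is locally generated by $\mu$ elements. Then each minimal subscheme of the class is cut out by $\mu+3$ forms on a finite cover.*

*Proof.* By [13, theorem 3.26], a twist of the ideal sheaf of a minimal subscheme is a quotient of $\mathcal N_0$. Apply theorem 2.7 with $\ell=\mu$ and $c=2$. $\square$

For general members of a locally Cohen-Macaulay class, the bound does not depend on the class at all.

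**Definition 3.6.** For $n\ge2$, let $\kappa$ be the largest integer with $\kappa(\kappa+1)\le n$, so that $\sqrt n-2<\kappa<\sqrt n$. Consider an even linkage class of locally Cohen-Macaulay subschemes of codimension two in $\mathbb P^n$. Let $\mathcal N$ be an ample, globally generated bundle of rank $r>\kappa$ in the corresponding stable equivalence class. Such bundles are obtained by adding line bundles and twisting. The degeneracy scheme of $r-1$ general sections of $\mathcal N$ is called a *general degeneracy locus* of the class.

We use two facts about the general map $\phi:\mathcal O^{r-1}\to\mathcal N$. Let $D_j$ be the locus where $\phi$ has rank at most $r-1-j$. Because $\mathcal N$ is globally generated, $D_j$ is empty or of pure codimension $j(j+1)$ [8]. Over $\mathbb C$, because $\mathcal N$ is ample, $D_j$ is nonempty when $j\le r-1$ and $j(j+1)\le n$ [6].

By the first fact and the Hilbert-Burch theorem, the cokernel of $\phi$ is a twist of the ideal sheaf of $Y=D_1$. The scheme $Y$ is nonempty, since otherwise $\mathcal N$ would split off $\mathcal O^{r-1}$ and would not be ample. Thus $Y$ belongs to the given class.

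**Theorem 3.7.** *Let $Y\subset\mathbb P^n$ be a general degeneracy locus of any even linkage class of locally Cohen-Macaulay subschemes of codimension two.*

1. *$Y$ is cut out by $\kappa+4$ forms on a finite cover.*
2. *Every basic double link of $Y$ of positive height is cut out by $\kappa+4$ forms on $\mathbb P^n$ itself.*
3. *If $k=\mathbb C$, then $Y$ is not cut out by fewer than $\kappa+1$ forms on any finite cover.*

*Proof.* The locus $D_{\kappa+1}$ is empty, so $\phi$ has rank at least $r-1-\kappa$ at every point. Its cokernel is therefore locally generated by $\kappa+1$ elements, and so is $\mathcal I_Y$. Part (1) follows from theorem 2.7 with $\ell=\kappa+1$ and $c=2$.

A basic double link of positive height has support $Y\cup M$, where $M$ is the complete intersection of a hypersurface containing $Y$ with another hypersurface. Outside $M$ this set agrees with $Y$. Part (2) follows from theorem 2.5 with $t=2$.

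For (3), choose a closed point $y\in D_\kappa$ and let $A=\mathcal O_{\mathbb P^n,y}$. The ideal $I\subset A$ of $Y$ is generated by the maximal minors of a $(\kappa+1)\times\kappa$ matrix with entries in the maximal ideal. These entries define $D_\kappa$, which has codimension $\kappa(\kappa+1)$, so they form a regular sequence. Thus $A$ is faithfully flat over the local ring at the origin of the space of such matrices.

Bruns and Schwänzl [3] show that in characteristic zero the ideal of $t\times t$ minors of a generic $p\times q$ matrix has nonzero local cohomology in degree $pq-t^2+1$. In our case this degree is $\kappa+1$. The cohomology module is graded, so it remains nonzero after localizing at the origin. Hence $H_I^{\kappa+1}(A)\ne0$.

Now let $\pi:X\to\mathbb P^n$ be finite and surjective with $X$ integral, and put $A'=(\pi_*\mathcal O_X)_y$. Since $A$ is normal and contains $\mathbb Q$, the trace splits the inclusion $A\subset A'$. Therefore $H_I^{\kappa+1}(A')\ne0$, and $IA'$ is not generated up to radical by $\kappa$ elements. $\square$
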